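\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\uu}{\mathsf u}
\newcommand{\V}{\mathcal V}
\newcommand{\NN}{\mathcal N_p}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{D(2|1;\zeta)}
\newcommand{\oo}{{\bar 0}}
\newcommand{\one}{{\bar 1}}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ve}{\varepsilon}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ad}{\operatorname{ad}}
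\newcommand{\gr}{\operatorname{gr}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\ind}{\operatorname{ind}}

\title{Cohomology of Frobenius kernels of basic supergroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Supergroups, Frobenius kernels, cohomology, restricted nullcone.}
\subjclass[2020]{Primary 20G10, 17B56; Secondary 17B50, 17B25}

\begin{document}

\begin{abstract}
We compute the cohomology ring of the first Frobenius kernel of $GL(m|n)$ in every odd characteristic. We also compute it for the three exceptional supergroups and for most orthosymplectic supergroups, under explicit bounds on the characteristic.
\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be an algebraic supergroup of basic type over an algebraically closed field $k$ of characteristic $p>2$, with Lie superalgebra $\g$ and first Frobenius kernel $G_{(1)}$. The simple $G$-modules are classified; for the exceptional types $\D$, $G(3)$ and $F(3|1)$ this is the work of Cheng, Shu and Wang \cite{CSW}. Much less is known about the extensions between them. The first object to understand is the ring $H^*(G_{(1)},k)$. It acts on all extension groups of $G_{(1)}$-modules, and its spectrum carries their support varieties.

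For a reductive group and $p$ larger than the Coxeter number, this ring is the coordinate ring of the nilpotent cone, by Friedlander and Parshall \cite{FP86} and Andersen and Jantzen \cite{AJ84}. For smaller $p$ its spectrum is known \cite{SFB97}, and the quantum analogue of the ring was computed in \cite{BNPP14}. To our knowledge the ring itself has remained undetermined even for $GL_m$ with $p<m$. For supergroups, Drupieski proved finite generation \cite{Dr13}. Drupieski and Kujawa identified the spectrum for $GL(m|n)$ up to a finite morphism \cite{DK19}, and for infinitesimal unipotent supergroups up to homeomorphism \cite{DK21}, the latter by means of the detection theorem of \cite{BIKP21}. The variety which appears in their work is the \emph{restricted nullcone}
\[
\V(\g)=\big\{(u,v)\in\g_\oo\times\g_\one \;\big|\; [u,v]=0,\ \ u^{[p]}+\tfrac12[v,v]=0\big\}.
\]
Results on the spectrum do not see nilpotent classes, and they do not determine the individual cohomology groups.

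\vspace{3mm}

In this paper we determine the ring. Give the coordinates of $u$ degree $2$ and those of $v$ degree $p$. Our main result is the following (Theorems \ref{thm:GL}, \ref{thm:osp} and \ref{thm:exc}).

\smallskip
{\em Let $G$ be one of the following supergroups:
\begin{itemize}
\item $GL(m|n)$ or $\D$, with $p\ge3$;
\item $F(3|1)$ with $p\ge5$, or $G(3)$ with $p\ge7$;
\item $OSp(m|2n)$ with $m$ even or $m>2n$, and $p>\max(m,2n)$.
\end{itemize}
Then $\V(\g)$ is irreducible, and $H^*(G_{(1)},k)$ is isomorphic, as a graded $G_\oo$-algebra, to the Frobenius twist of the coordinate ring of the normalization of $\V(\g)$. For $GL(m|n)$ the variety $\V(\g)$ is already normal. It is a transversal slice in $\{X\in\gl_N\mid X^p=0\}$, where $N=m+(p-1)n$.}
\smallskip

The case $n=0$ settles the problem for $GL_m$ at all odd primes. We do not treat $OSp(2r+1|2n)$ with $r<n$, or $G(3)$ with $p\le5$. Outside type $A$ we do not decide whether the normalization is needed.

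\vspace{3mm}

The proof has three steps. We first show that Frobenius twists of tilting modules preserve a parity condition on complexes of modules over a reductive group. The formalism is that of Cline, Parshall and Scott \cite{CPS93}. Numerical counterparts of our statement are the ribbon Pieri rule \cite{LT00} and the positivity theorem of Grojnowski and Haiman \cite{GH07}. Parity forces several spectral sequences to degenerate, and it shows that the cohomology has no torsion along a certain closed subset. Next we compute the generic rank of the cohomology by turning a subalgebra of $\g$ into a differential graded algebra, with differential $\ad x$ for an odd element $x$ of square zero. This combines the idea of the Duflo--Serganova functor \cite{DS05} with that of the Cartier isomorphism. Finally, a depth estimate gives normality.

\vspace{3mm}

Section~\ref{sec:pre} recalls the map from cohomology to functions on $\V(\g)$. Section~\ref{sec:parity} proves the parity theorem and treats $GL_m$. Section~\ref{sec:graded} computes the cohomology ring of a supergroup with a suitable short grading. The result is applied to the classical types in Section~\ref{sec:classical}, and to the exceptional types in Section~\ref{sec:exc}.

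\section{Frobenius kernels and restricted nullcones}\label{sec:pre}

\subsection{Conventions}

Throughout, $k$ is algebraically closed of characteristic $p>2$. For a restricted Lie superalgebra $\g$ we write $\uu(\g)$ for its restricted enveloping algebra, and $v^2=\frac12[v,v]$ for odd $v$. If $\g=\operatorname{Lie}G$, we put
\[
R=H^*(G_{(1)},k)=H^*(\uu(\g),k).
\]
This algebra is finitely generated \cite{Dr13}. It is graded by cohomological degree and by parity. We call such a bigraded space \emph{diagonal} if its component of degree $n$ has parity $n$. The diagonal part of $R$ is commutative. A spectral sequence with a diagonal page degenerates at that page, because differentials raise degree by one and preserve parity.

We give $\V=\V(\g)$ its reduced structure and grade $k[\V]$ as in the Introduction. For a Lie algebra $\fs$ we write $\NN(\fs)=\V(\fs)=\{u\mid u^{[p]}=0\}$. The subalgebra $A^p$ of $p$th powers in a reduced algebra $A$ is identified with the Frobenius twist $A^{(1)}$.

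\subsection{Evaluation of cohomology classes}

The following construction is due to \cite{SFB97} for groups and to \cite{DK21} for supergroups. Let $P=k[\mathsf x,\mathsf y]/(\mathsf x^p+\mathsf y^2)$, with $\mathsf x$ even and $\mathsf y$ odd. The diagonal part of the Ext algebra of this hypersurface is $k[y]$, where $y\in\Ext^1_P(k,k)$ is dual to $\mathsf y$. A point $(u,v)\in\V$ defines an algebra map $\al_{u,v}\colon P\to\uu(\g)$. For a diagonal class $z$ of degree $n$, define $\psi(z)$ by
\[
\al_{u,v}^*(z)=\psi(z)(u,v)\,y^n .
\]

\begin{lem}\label{lem:psi}
The map $\psi$ is a $G_\oo$-equivariant algebra homomorphism to $k[\V]$. It multiplies degrees by $p$ and commutes with restriction to restricted subalgebras. There is an equivariant map $h\colon(\g_\oo^*)^{(1)}\to R^2$ with $\psi(h(\xi))=\xi(u)^p$.
\end{lem}

\begin{proof}
The function $\psi(z)$ is obtained by evaluating a cocycle for $z$ on the image of a fixed cycle in the bar complex of $P$. Hence it is regular. Replacing $(u,v)$ by $(s^2u,s^pv)$ multiplies $y$ by $s^p$, which gives the degree. Equivariance and naturality are clear.

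Let $h(\xi)$ be the Hochschild class. It is the extension of $\uu(\g)$ by $k$ obtained from $U(\g)$ by sending $w^p-w^{[p]}$ to $\xi(w)^p$, for $w\in\g_\oo$. In this extension $u$ and $v$ commute, and $u^p+v^2=u^p-u^{[p]}$ becomes $\xi(u)^p$. So $h(\xi)$ pulls back to $\xi(u)^py^2$, up to a fixed sign which we absorb into $h$.
\end{proof}

\section{Parity vanishing for reductive groups}\label{sec:parity}

\subsection{Even complexes}

Let $L$ be a connected reductive group with weight lattice $\mathbb X$ and Weyl group $W$. We follow \cite{Jan03}, writing $\Delta(\la)$ and $\nabla(\la)$ for the Weyl and induced modules. Put $\la^*=-w_0\la$ and $I(\nu)=R\ind_B^L\nu$. Let $[n]\in\{0,\dots,p-1\}$ be the residue of $n$, and set
\[
e(\nu)=\sum_{\beta>0}\big[\langle\nu+\rho,\beta^\vee\rangle\big]\ \in\Z/2 .
\]
Two weights are \emph{linked} if they lie in the same set $W\cdot\nu+p\mathbb X$. A \emph{parity function} is a map $\ve\colon\mathbb X\to\Z/2$ such that $\ve-e$ is constant on linkage classes. Then $\ve^*(\nu)=\ve(\nu^*)$ is also a parity function. Since $p$ is odd, we have, for a simple root $\al$,
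\begin{equation}\label{eq:eps}
\ve(\nu+p\eta)=\ve(\nu),\qquad
\ve(s_\al\cdot\nu)=\ve(\nu)+1\ \text{ if }\ p\nmid\langle\nu+\rho,\al^\vee\rangle .
\end{equation}

A bounded complex $M$ of finite-dimensional $L$-modules is \emph{$\ve$-even}, or just \emph{even}, if $\Ext^i_L(\Delta(\la),M)=0$ whenever $i\not\equiv\ve(\la)$. Even objects are closed under extensions and direct summands. They are exactly the iterated extensions of objects $\nabla(\la)[-i]$ with $i\equiv\ve(\la)$; cf.\ \cite{CPS93}. Indeed, if $\la$ is maximal in a finite saturated set containing the weights of $M$, then $M$ maps to $\bigoplus_i\Ext^i_L(\Delta(\la),M)\otimes\nabla(\la)[-i]$. The cocone is even and has its weights in a smaller saturated set. A graded module is called even if its components are.

For a simple root $\al$, put $n=\langle\nu+\rho,\al^\vee\rangle$. By \cite[II.5.2--5.4]{Jan03},
\begin{equation}\label{eq:bott}
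I(\nu)=0\ \text{ if } n=0,\qquad I(s_\al\cdot\nu)\cong I(\nu)[-1]\ \text{ if }0<n\le p .
\end{equation}

\begin{lem}\label{lem:bott}
Suppose that $\langle\nu+\rho,\beta^\vee\rangle>-p$ for all $\beta>0$. If $\nu+\rho$ is singular, then $I(\nu)=0$. Otherwise $I(\nu)\cong\nabla(w\cdot\nu)[-\ell(w)]$, where $w\cdot\nu$ is dominant. In both cases $I(\nu)[-\ve(\nu)]$ is even.
\end{lem}

\begin{proof}
The hypothesis is preserved by reflection in a simple root $\al$ with $\langle\nu+\rho,\al^\vee\rangle<0$. Apply \eqref{eq:eps} and \eqref{eq:bott} repeatedly, and finish with Kempf vanishing.
\end{proof}

\subsection{Frobenius twists of tilting modules}

Call $L$ \emph{admissible} if it is a product of groups of the form $GL_n$, $\mathrm{Spin}_m$ ($m\ge3$), $Sp_{2n}$ with $p>n$, or $G_2$ with $p\ge7$.

\begin{prop}\label{prop:twist}
Let $L$ be admissible. If $M$ is even and $X$ is a tilting module, then $M\otimes X^{(1)}$ is even.
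\end{prop}

\begin{proof}
The modules $X$ with this property are closed under sums, tensor products and summands. Every indecomposable tilting module is a summand of a tensor product of minuscule modules and copies of the $7$-dimensional module of $G_2$. It suffices to see this for fundamental weights. For $GL_n$ use exterior powers and characters. For $\mathrm{Spin}_m$ use the spin modules and their products in pairs. For $Sp_{2n}$ and $G_2$, use exterior powers of degree less than $p$ of the natural module.

So let $X$ be minuscule; we may assume $M=\nabla(\mu)$ with $\ve(\mu)=0$. By the tensor identity, $\nabla(\mu)\otimes X^{(1)}$ is an iterated extension of the complexes $I(\mu+p\eta)$, where $\eta$ runs over the weights of $X$. These are even by Lemma~\ref{lem:bott}, since $\langle\mu+p\eta+\rho,\beta^\vee\rangle\ge1-p$. The remaining case follows from the next lemma and the K\"unneth formula.
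\end{proof}

\begin{lem}\label{lem:G2}
Let $L=G_2$ and $p\ge7$, and let $E$ be the $7$-dimensional module. If $\ve(\mu)=0$, then $\nabla(\mu)\otimes E^{(1)}$ is even.
\end{lem}

\begin{proof}
Let $\al$ and $\gamma$ be the short and long simple roots. The weights of $E$ are $0$ and $\pm\beta_j$, where $\beta_1=\al$, $\beta_2=\al+\gamma$, $\beta_3=2\al+\gamma$. Put $c_j=\langle\mu+\rho,\beta_j^\vee\rangle$, so that $c_1<c_2<c_3$. Lemma~\ref{lem:bott} applies to $\mu+p\eta$ for every weight $\eta$ of $E$, except for $\eta=-\beta_j$ with $c_j\le p$. We write $\nabla_\al$ and $\Delta_\al$ for induced and Weyl modules of the minimal parabolic subgroup $P_\al$.

Suppose that $c_1\le p$. The weights $\al,0,-\al$ form a simple $P_\al$-subquotient $E'$ of $E$. If $c_1=p$, then $\nabla_\al(\mu)\otimes E'^{(1)}\cong\nabla_\al(\mu+p\al)$. If $c_1<p$, the representation theory of $SL_2$ gives an exact sequence
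\[
0\to\nabla_\al(\mu)\otimes E'^{(1)}\to\nabla_\al(\mu+p\al)\to\nabla_\al(s_\al\cdot(\mu-p\al))\to\nabla_\al(\mu)\to0 .
\]
Lemma~\ref{lem:bott} applies to the last three weights. So the contribution of $E'$ is even, and it contains the single copy $\nabla(\mu)[-2]$ of $\nabla(\mu)$.

Suppose that $c_j\le p$, where $j=2$ or $3$. Let $w=s_\gamma$ or $s_\gamma s_\al$ respectively, so that $w\beta_j=\al$. Put $\nu=w\cdot\mu$ and $\nu'=s_\al\cdot(\nu-p\al)$. Applying \eqref{eq:bott} $j-1$ times gives
\[
I(\mu-p\beta_j)\cong I(\nu-p\al)[1-j],\qquad I(\nu)\cong\nabla(\mu)[1-j].
\]
If $c_j=p$, then $\nu'=\nu$ and $I(\mu-p\beta_j)\cong\nabla(\mu)[1-2j]$. If $c_j<p$, then $\nu-p\al$ induces to $\Delta_\al(\nu')[-1]$ on $P_\al$, and there is an exact sequence
\[
0\to\nabla_\al(\nu)\to\Delta_\al(\nu')\to\nabla_\al(\nu')\to\nabla_\al(\nu)\to0 .
\]
So $I(\mu-p\beta_j)$ is an iterated extension of $\nabla(\mu)[1-2j]$, $I(\nu')[-j]$ and $\nabla(\mu)[-2j]$. The middle term is even by \eqref{eq:eps} and Lemma~\ref{lem:bott}.

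When $c_1\le p$, no other copies of $\nabla(\mu)$ occur. This is because, for a root $\eta$, the vectors $\mu+\rho+p\eta$ and $\mu+\rho$ have the same length only if $\langle\mu+\rho,\eta^\vee\rangle=-p$.

Put $F^i(\la,\mu)=\Ext^i_L(\Delta(\la),\nabla(\mu)\otimes E^{(1)})$ and $N^i(\mu)=F^i(\mu,\mu)$. We have shown that $F^i(\la,\mu)$ has the required parity for $\la\ne\mu$, and that $N^{\rm odd}(\mu)=0$ if $c_2>p$. If $c_2\le p$, then $\mu$ lies in the lowest alcove, on the wall $c_3=p$, in the second alcove, or on the wall $c_2=p$.

Translation functors commute with $-\otimes E^{(1)}$, so $N^*(\mu)$ depends only on the facet of $\mu$. Let $\mu$ lie on the wall between the dominant alcoves of $\la<\la'$ in $W_p\cdot0$. Adjunction and \cite[II.7.19]{Jan03} give exact sequences
\begin{gather*}
\cdots\to N^i(\la)\to N^i(\mu)\to F^i(\la,\la')\to N^{i+1}(\la)\to\cdots,\\
\cdots\to F^i(\la,\la')\to N^i(\mu)\to N^i(\la')\to F^{i+1}(\la,\la')\to\cdots.
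\end{gather*}
Here $F^i(\la,\la')=0$ for even $i$, since $e(\la)\ne e(\la')$.

For the lowest alcove, $N^*(0)=H^*(L,E^{(1)})$ is one-dimensional and lies in degree $6$. This follows from \cite[II.12.12--12.13]{Jan03}, since the only generalized exponent of $E$ is $3$. On the wall $c_3=p$, the copies of $\nabla(\mu)$ found above lie in degrees $2,3,4,5$. The first sequence shows that $N^*(\mu)$ vanishes in even degrees, and its Euler characteristic is zero. Hence $N^*(\mu)=0$. The two sequences now show that, for the second alcove, $N^*$ lies in degree $4$. On the wall $c_2=p$ the copies lie in degrees $2,3$. The first sequence gives $N^2(\mu)=0$, and hence $N^3(\mu)=0$.
\end{proof}

Every finite-dimensional module $M$ embeds in a tilting module, namely $M\otimes St_r\otimes St_r^*$ for large $r$. Since $k[L]$ is injective, it follows that
\begin{equation}\label{eq:factor}
\text{every map from $M$ to $k[L]$ factors through a tilting module.}
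\end{equation}

\begin{prop}\label{prop:odd}
Let $L$ be admissible. If $M$ is $\ve$-even and $M'$ is $\ve^*$-even, then $H^i(L_{(1)},M\otimes M')=0$ for odd $i$.
\end{prop}

\begin{proof}
We have $H^i(L_{(1)},-)=H^i(L,-\otimes k[L]^{(1)})$. By \eqref{eq:factor} it suffices to show that $H^i(L,M\otimes M'\otimes X^{(1)})=0$ for $X$ tilting and $i$ odd. We may assume $M'=\nabla(\la^*)[-\ve(\la)]$. The group is then $\Ext_L^{i-\ve(\la)}(\Delta(\la),M\otimes X^{(1)})$, which vanishes by Proposition~\ref{prop:twist}.
\end{proof}

\subsection{The cohomology ring for $GL_m$}

The variety $\NN=\NN(\gl_m)$ is the closure of the conjugacy class of Jordan type $(p^q,r)$, where $m=pq+r$ and $0\le r<p$. It is normal and Gorenstein, and its ideal in $k[\gl_m]$ has a good filtration \cite{Do90,MvdK92}.

\begin{thm}\label{thm:even}
For $G=GL_m$ and every odd $p$, the map $\psi$ is an isomorphism from $H^*(G_{(1)},k)$ onto $k[\NN]^p$.
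\end{thm}

\begin{proof}
Assume $m\ge2$, the case $m=1$ being trivial. Odd cohomology vanishes by Proposition~\ref{prop:odd}. The functions in $\psi(R)$ are $\g$-invariant, so they have zero differential on the dense orbit. By normality they are $p$th powers. With Lemma~\ref{lem:psi} this gives $\psi(R)=k[\NN]^p$. We obtain maps
\[
\theta_X\colon H^*(G,X^{(1)})\longrightarrow(k[\NN]\otimes X)^G,
\]
natural in the $G$-module $X$, and $\theta_{k[G]}$ is identified with $\psi$. We claim that $\theta_X$ is bijective when $X$ is tilting. We may assume that $X$ is a tensor product of modules $\Lambda^s(k^m)$ and $\det^{-1}$.

Touz\'e \cite{To10} constructed classes $c[d]\in H^{2d}(G,\Gamma^d(\g)^{(1)})$ which lift the powers $c[1]^{\cup d}$ of the Friedlander--Suslin class. By \cite{SFB97}, $\theta_\g(c[1])$ is a nonzero multiple of the inclusion $\NN\to\g$. Pushing $c[d]$ forward along the elements of $\Hom_G(\Gamma^d\g,X)=(k[\g]_d\otimes X)^G$, we see that the image of $\theta_X$ contains that of $(k[\g]\otimes X)^G$. As the ideal of $\NN$ has a good filtration, $\theta_X$ is surjective.

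We now count dimensions. Encode a dominant weight $\mu$ by the set $\{\mu_i+m-i\}$. By Lemma~\ref{lem:bott}, the terms in $\nabla(\mu)\otimes\Lambda^s(k^m)^{(1)}$ correspond to the ways of adding $p$ to $s$ elements of this set while keeping all elements distinct. All terms are even, so none cancel in $\Ext^*_G(\Delta(\la),-)$. When the elements are separated by their residues modulo $p$, this rule becomes the Pieri rule for the complex Levi subgroup $M=GL_{q+1}^{\,r}\times GL_q^{\,p-r}$. Hence
\[
\dim H^*(G,X^{(1)})=\dim X_\C^M ,
\]
where $X_\C$ is the same tensor product over $\C$.

Let $C$ be the centralizer of a nilpotent matrix of type $(p^q,r)$; it is smooth over $\Z$. The boundary of the dense orbit has codimension at least two, so $(k[\NN]\otimes X)^G=X^C$. By semicontinuity, $\dim X^C\ge\dim X_\C^C$. The orbit is the Richardson orbit of $M$, so $\dim X_\C^C=\dim X_\C^M$ by \cite{BK79}. Thus the surjection $\theta_X$ is bijective.

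Finally, let $\theta_{k[G]}(z)=0$. The class $z$ comes from a class $z'$ with coefficients in a finite-dimensional submodule $X'\subset k[G]$, and $\theta_{X'}(z')=0$. By \eqref{eq:factor} the inclusion of $X'$ factors through a tilting module $X$. The image of $z'$ in $H^*(G,X^{(1)})$ is zero by the claim. Hence $z=0$.
\end{proof}

\section{Supergroups with a short grading}\label{sec:graded}

\subsection{The hypotheses}\label{sec:hyp}

Let $G_\oo$ be connected reductive, and let $\g$ be a restricted subalgebra of some general linear Lie superalgebra. Suppose that a cocharacter of $G_\oo$ defines a grading
\[
\g=\g_{-2}\oplus\g_{-1}\oplus\fl\oplus\g_1\oplus\g_2,
\]
in which $\g_{\pm1}$ is odd and the other components are even. Let $L$ be the centralizer of the cocharacter in $G_\oo$. Put $\fn^\pm=\g_{\pm1}\oplus\g_{\pm2}$ and $c=\dim\g_{\pm2}$. Let $Z^\pm\subset\g_{\pm1}$ be the subschemes defined by $v^2=0$, and write $Z=Z^+$. We assume that the following conditions hold, both for this grading and for the opposite one.

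\begin{itemize}
\item[(A1)] The group $L$ is admissible. The module $k[Z]$ has a good filtration, and some parity function $\ve$ vanishes on the set $\Lambda$ of highest weights of its factors. The corresponding set for $k[Z^-]$ is $\Lambda^*$.
\item[(A2)] The scheme $Z$ is integral, of codimension $c$ in $\g_1$. It has a dense orbit $O=L\cdot x$, with $[\fl,x]=T_xZ$. Its boundary $Z\setminus O$ is the zero set of the image of an $L$-map from a tilting module $Y$ to a homogeneous component of $k[Z]$.
\item[(A3)] Let $\fl^x$ be the centralizer of $x$ in $\fl$, and let $\fa=[x,\g_{-1}]$. The maps $\ad x$ give an exact sequence $0\to\g_{-2}\to\g_{-1}\to\fa\to0$. There is a connected reductive subgroup $S\subset L$ fixing $x$, with Lie algebra $\fs$, such that $\fl^x=\fs\oplus\fa$. The variety $\NN(\fs)$ is normal and irreducible, and $H^*(S_{(1)},k)\cong k[\NN(\fs)]$ as graded spaces.
\item[(A4)] There is a complement $\fa'$ to $\fs$ in $\fl^x$ such that $u^{[p]}\in\fa$ for all $u\in\fa'+\NN(\fs)$. Some element of $\fa'$ acts invertibly on $\g_2$.
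\end{itemize}

\begin{lem}\label{lem:GLhyp}
These conditions hold for $GL(m|n)$, for every odd $p$.
\end{lem}

\begin{proof}
We may assume $m\ge n$. Take $L=GL_m\times GL_n$, $\g_1=\Hom(k^n,k^m)$ and $c=0$. Transposition exchanges the two gradings. The orbit $O$ consists of the injective maps, and $Y$ is spanned by the maximal minors.

By the Cauchy filtration, $\Lambda$ consists of the weights $(\mu^*,\mu)$, where $\mu$ is a partition with at most $n$ parts. In the sum defining $e(\mu^*,\mu)$, the terms $[\mu_i-i-\mu_j+j]$ with $i<j\le n$ occur twice. The remaining terms add up to a symmetric function of the residues $[\mu_i-i]$, $i\le n$. Linkage for the factor $GL_n$ determines the multiset of these residues. So $e$ takes equal values on linked elements of $\Lambda$, which gives (A1).

Projection to $\gl_m$ identifies $\fl^x$ with the stabilizer of $\operatorname{im}x$, and $\fa$ with the restricted ideal of matrices whose image lies in $\operatorname{im}x$. Take $S=GL_{m-n}$ and $\fa'=\fa$, and apply Theorem~\ref{thm:even}.
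\end{proof}

\subsection{The associated graded ring}

We define the \emph{level} to be the grading, on $R$ and on rings of functions, for which linear forms on $\g_j$ have level $j$. Put
\[
\mathcal H=H^*(L_{(1)},k[Z]\otimes k[Z^-]).
\]

\begin{prop}\label{prop:gr}
The algebra $R$ is diagonal. It has an $L$-stable multiplicative filtration, finite in each degree, such that the associated graded algebra has a second such filtration with
\[
\gr\gr R\cong S(\g_2^*)^{(1)}\otimes S(\g_{-2}^*)^{(1)}\otimes\mathcal H .
\]
Here $(\g_{\pm2}^*)^{(1)}$ has degree $2$, and $\g_{\pm1}^*$ has degree $1$.
\end{prop}

\begin{proof}
The Hochschild--Serre spectral sequence for the central ideal $\g_2$ of $\fn^+$ has
\[
E_2=k[\g_1]\otimes\Lambda(\g_2^*)\otimes S(\g_2^*)^{(1)} .
\]
The last factor consists of permanent cycles, for reasons of level. The differential $d_2$ is the Koszul differential of the equations of $Z$, which form a regular sequence. Therefore
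\[
H^*(\uu(\fn^+),k)\cong k[Z]\otimes S(\g_2^*)^{(1)} .
\]
This is an isomorphism of $L$-algebras: $k[Z]$ is obtained by inflation, and $(\g_2^*)^{(1)}$ is the part of degree $2$ and level $2p$. The same holds for $\fn^-$.

Filter $\uu(\g)$ by giving $\g_j$ degree $|j|$. The associated graded algebra is $\uu(\g')$, where $\g'=\fl\ltimes(\fn^+\times\fn^-)$. So there is a spectral sequence from $H^*(\uu(\g'),k)$ to $R$. The Hochschild--Serre spectral sequence for $\fn^+\times\fn^-\subset\g'$ starts from the algebra in the statement. That algebra is diagonal, by (A1) and Proposition~\ref{prop:odd}. Hence both spectral sequences degenerate.
\end{proof}

From now on $\gr$ denotes this iterated associated graded algebra. The part of $R^2$ of level $\pm2p$ has dimension $c$. It therefore equals $h((\g_{\pm2}^*)^{(1)})$, because $h$ is injective there by Lemma~\ref{lem:psi}. Choose a basis $\mathbf z^\pm$ of it. The symbols of $\mathbf z^+,\mathbf z^-$ are polynomial variables in $\gr R$, so these classes form a regular sequence in $R$.

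Let $f_1,f_2,\dots\in k[Z]$ be the $p$th powers of the images of a basis of $Y$. They define elements of $\mathcal H$. Let $f_1',f_2',\dots$ be the corresponding elements for $Z^-$.

\begin{lem}\label{lem:depth}
No nonzero element of $\mathcal H$ is killed by all the $f_i$. The Koszul cohomology of $\mathcal H$ with respect to all the $f_i$ and $f_j'$ vanishes in degrees $0$ and $1$.
\end{lem}

\begin{proof}
Write $A=k[Z]$ and $B=k[Z^-]$. Multiplication by the $f_i$ gives an exact sequence of $L$-modules
\[
0\to A\to A\otimes Y^{*(1)}\to Q\to0 .
\]
The middle term is $\ve$-even by Proposition~\ref{prop:twist}. Since $\Ext_L^{>0}(\Delta(\la),A)=0$, the module $Q$ is $\ve$-even too. By Proposition~\ref{prop:odd}, the sequence stays short exact under $H^*(L_{(1)},-\otimes M')$, for every $\ve^*$-even $M'$. Taking $M'=B$ proves the first assertion. It also identifies the cokernel of $\mathcal H\to\mathcal H\otimes Y^{*(1)}$ with $H^*(L_{(1)},Q\otimes B)$. By the symmetric argument, no nonzero element of this cokernel is killed by all the $f_j'$.

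A Koszul $1$-cocycle $(a_i,b_j)$ satisfies $f_j'a_i=f_ib_j$. So $(a_i)$ vanishes in the cokernel, that is, $a_i=f_ig$ for some $g\in\mathcal H$. Then $b_j-f_j'g$ is killed by all the $f_i$. Hence it is zero, and the cocycle is a coboundary.
\end{proof}

\subsection{A section of the restricted nullcone}

Write the points of $\V$ as $u=u_2+u_0+u_{-2}$ and $v=a+b$, with $a\in\g_1$ and $b\in\g_{-1}$. Put
\[
\bar R=R/(\mathbf z^+),\qquad \V^+=\{(u,v)\in\V\mid u_2=0\}_{\rm red}.
\]
Then $\psi$ induces a map $\bar\psi\colon\bar R\to k[\V^+]$. The map $(u,v)\mapsto a$ sends $\V^+$ to $Z$. Let $\V^+_O$ be the preimage of $O$.

Define the \emph{excess} of a cohomology class to be its degree minus its level. Define the excess of a function on $\V^+$ to be its degree minus $p$ times its level. Then $\bar\psi$ multiplies excess by $p$. The coordinates of $a,u_0,b,u_{-2}$ have excess $0,2,2p,2p+2$. Subscripts on $\bar R$ and $k[\V^+]$ will refer to the excess.

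By Proposition~\ref{prop:gr}, restriction to $\uu(\fn^+)$ gives
\[
\bar R_0\cong H^0(L_{(1)},k[Z])\supset k[Z]^p .
\]
A function of excess zero on $\V^+$ depends only on $a$, so it is determined by its values at the points $(0,a)$. The map $\al_{0,a}$ factors through $\uu(\fn^+)$, and it pulls $\eta\in\g_1^*$ back to $\eta(a)y$. Hence $\bar\psi$ restricts on $\bar R_0$ to the inclusion into $k[Z]$. In particular $\bar\psi$ is $k[Z]^p$-linear.

\begin{lem}\label{lem:powers}
The image of $\psi$ contains $k[\V]^p$.
\end{lem}

\begin{proof}
By naturality we may assume that $\g=\gl(m|n)$, to which the discussion above applies by Lemma~\ref{lem:GLhyp}. Here $\bar R=R$ and $\V^+=\V$. So the image contains the $p$th powers of the coordinates of $a$. The opposite grading gives those of $b$, and Lemma~\ref{lem:psi} gives those of $u$.
\end{proof}

This lemma is also a consequence of the calculations in \cite{DK19}. Now consider the graded variety
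\[
F_0=\fa'\times\NN(\fs)\times\g_{-2},
\]
where the coordinates on the first two factors have degree $2$ and those on the last have degree $2p$.

\begin{lem}\label{lem:upper}
The module $\bar R_d$ is finitely generated and torsion-free over $k[Z]^p$. Its rank is at most $\dim k[F_0]_d$.
\end{lem}

\begin{proof}
We have $\gr\bar R=H^*(L_{(1)},k[Z]\otimes H^*(\uu(\fn^-),k))$. Each excess component is finitely generated over $k[Z]^p$. Its torsion submodule is $L$-stable, hence supported on $Z\setminus O$, hence zero by Lemma~\ref{lem:depth}.

Over $O$, all terms of the cochain complex and all its cohomology modules are locally free, by equivariance. So the rank can be computed on the fibre at $x$. By (A2), the corresponding fibre of $k[Z]$ over $k[Z]^p$ is the module coinduced from the trivial $\uu(\fl^x)$-module to $\uu(\fl)$. By Shapiro's lemma, the fibre of $\gr\bar R$ is
\[
H^*\big(\uu(\fl^x),H^*(\uu(\fn^-),k)\big).
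\]
This space is diagonal, being a quotient of $\gr\bar R$. It therefore has the same graded dimension as $H^*(\uu(\fc),k)$, where $\fc=\g_{-2}\oplus\g_{-1}\oplus\fl^x$.

The derivation $\partial=\ad x$ makes $\uu(\fc)$ a finite-dimensional differential graded algebra, concentrated in nonpositive degrees. The total degree on its cobar complex is the excess. The cohomology for the cobar differential alone is $H^*(\uu(\fc),k)$, which is diagonal and so lies in even total degrees. Consequently
\[
\rk\bar R_d=\dim\Ext^d_{(\uu(\fc),\partial)}(k,k).
\]

Now $\fc=\fs\oplus\mathfrak i$, where $\mathfrak i=\g_{-2}\oplus\g_{-1}\oplus\fa$ is an ideal, and $(\mathfrak i,\partial)$ is acyclic by (A3). Filter $\uu(\fc)$ by giving $\fs$ degree $0$ and $\mathfrak i$ degree $1$. The associated graded algebra is $\uu(\fs)\ltimes\Sigma$, where $\Sigma$ is the supersymmetric algebra of $\mathfrak i$ modulo the $p$th powers of even generators.

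Split $\mathfrak i$ into two-term complexes, equivariantly for a maximal torus of $S$. Then $\Sigma$ is a tensor product of algebras $k[w]/(w^p)\otimes\Lambda(\eta)$. In each factor, either $w\in\fa$ and $\partial\eta=w$, or $w\in\g_{-2}$ and $\partial w=\eta$. In both cases the inclusion of $\Lambda(w^{p-1}\eta)$ is a quasi-isomorphism. The element $w^{p-1}\eta$ has degree $-1$ in the first case and $1-2p$ in the second. So $\Ext_\Sigma(k,k)$ is a polynomial algebra, with $\dim\fa$ generators of degree $2$ and $c$ generators of degree $2p$. All its weights are divisible by $p$, so $\fs$ acts trivially on it.

The spectral sequences for the filtration and for the semidirect product now bound $\Ext_{(\uu(\fc),\partial)}(k,k)$, degree by degree, by
\[
H^*(S_{(1)},k)\otimes\Ext_\Sigma(k,k).
\]
By (A3), this has the graded dimension of $k[F_0]$.
\end{proof}

\begin{lem}\label{lem:lower}
There is a graded closed embedding of $F_0$ into the fibre $F$ of $\V^+\to Z$ over $x$.
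\end{lem}

\begin{proof}
Choose a linear section $\sigma\colon\fa\to\g_{-1}$ of $\ad x$. For $u_0\in\fa'+\NN(\fs)$ and $w\in\g_{-2}$, put
\[
b=-\sigma(u_0^{[p]})+[x,w].
\]
Then $[x,b]=-u_0^{[p]}$, and so $[x,[u_0,b]]=0$. By (A3) there is a unique $u_{-2}\in\g_{-2}$ with $[u_{-2},x]+[u_0,b]=0$. The elements $u=u_0+u_{-2}$ and $v=x+b$ commute. The element $u^{[p]}+v^2$ lies in $\g_{-2}$ and commutes with $v$. It therefore commutes with $x$, and it vanishes by (A3). So $(u,v)\in F$. The map respects the gradings, and $u_0$ and $w$ are polynomial functions of $(u,v)$.
\end{proof}

\begin{prop}\label{prop:section}
The variety $\V^+_O$ is normal and irreducible, of dimension $\dim Z+\dim F_0$. The ring $\bar R$ is a domain. For each $i$, the map $\bar\psi$ induces an isomorphism
\[
\bar R[f_i^{-1}]\cong k[\V^+]^p[f_i^{-1}].
\]
\end{prop}

\begin{proof}
By equivariance, $k[\V^+]_d$ has rank $\dim k[F]_d$ over $k[Z]$. By Lemma~\ref{lem:powers}, $\bar\psi(\bar R_d)$ contains $(k[\V^+]_d)^p$. Lemmas \ref{lem:upper} and \ref{lem:lower} now give
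\[
\rk\bar R_d\le\dim k[F_0]_d\le\dim k[F]_d\le\rk\bar\psi(\bar R_d)\le\rk\bar R_d .
\]
So equality holds throughout, and $F=F_0$. The pullback of $\V^+_O$ along the smooth surjection $L\to O$ is thus $L\times F_0$, which proves the first assertion.

Since $\bar R_d$ is torsion-free, $\bar\psi$ is injective. The quotient $\bar\psi(\bar R_d)/(k[\V^+]_d)^p$ is equivariant and has rank zero, so it vanishes over $O$. This gives the isomorphisms. Finally, $\bar R$ embeds in the domain $\bar R[f_i^{-1}]$ for any nonzero $f_i$.
\end{proof}

\subsection{The cohomology ring}

\begin{thm}\label{thm:main}
Assume the hypotheses of \S\ref{sec:hyp}. Then $\V$ is irreducible, of dimension $\dim\g_\one+\dim\NN(\fs)$. If $\widetilde\V$ is its normalization, then $\psi$ is an isomorphism
\[
H^*(G_{(1)},k)\xrightarrow{\ \sim\ }k[\widetilde\V]^p .
\]
\end{thm}

\begin{proof}
\emph{Injectivity.} The sequence $\mathbf z^+$ is regular and homogeneous, and $\bar R$ is a domain. So $R$ is a domain, of dimension
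\[
\dim\V_O^++c=\dim\g_\one+\dim\NN(\fs).
\]
Let $U\subset G_\oo$ be the unipotent subgroup with Lie algebra $\g_2$. By (A4) there is a point $(u,v)\in\V^+_O$ such that $\ad u_0$ is invertible on $\g_2$. The map $U\to\g_2$, $g\mapsto(gu)_2$, is then \'etale at $1$. Hence the action map $U\times\V_O^+\to\V$ has an isolated point in one of its fibres, and $\dim\V\ge\dim R$. Since $\psi(R)\supset k[\V]^p$, the map $\psi$ is injective. We may therefore regard $R$ as a ring with
\[
k[\V]^p\subset R\subset k[\V].
\]
In particular $\V$ is irreducible, and $R$ is finite over $k[\V]^p$.

\emph{Birationality.} The elements $\mathbf z^+$ lie in $k[\V]^p$. By Proposition~\ref{prop:section}, the module $R/k[\V]^p$ vanishes modulo $\mathbf z^+$ at the points of $\V^+_O$. By Nakayama's lemma it vanishes near these points. So $R$ and $k[\V]^p$ have the same field of fractions.

\emph{Normality.} Let $\widetilde R$ be the normalization of $R$, and suppose that $N=\widetilde R/R$ is nonzero. Since $N$ is graded, its support meets the zero set of $\mathbf z^+,\mathbf z^-$. Let $\mathfrak q$ be a minimal prime of this intersection. Then $\dim N_{\mathfrak q}\le2c$.

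Choose homogeneous elements $\tilde f_i,\tilde f'_j\in R$ with symbols $f_i,f'_j$. If some $\tilde f_i$ is not in $\mathfrak q$, then $R_{\mathfrak q}/(\mathbf z^+)$ is normal by Proposition~\ref{prop:section}. As $\mathbf z^+$ is a regular sequence, $R_{\mathfrak q}$ is then normal \cite[5.12.7]{EGA}, contrary to the choice of $\mathfrak q$. So all the $\tilde f_i$ lie in $\mathfrak q$. Using the opposite grading, we find that all the $\tilde f_j'$ lie in $\mathfrak q$ as well.

By Proposition~\ref{prop:gr} and Lemma~\ref{lem:depth}, the Koszul cohomology of $\gr R$ with respect to the symbols of $\mathbf z^+,\mathbf z^-,\tilde f_i,\tilde f'_j$ vanishes in degrees less than $2c+2$. The same then holds for $R$. Hence $\operatorname{depth}R_{\mathfrak q}\ge2c+2$. By Ischebeck's theorem \cite[Theorem~17.1]{Mat86}, $\Ext^i_{R_{\mathfrak q}}(N_{\mathfrak q},R_{\mathfrak q})=0$ for $i<\operatorname{depth}R_{\mathfrak q}-\dim N_{\mathfrak q}$, and so for $i=1$. Thus $N_{\mathfrak q}$ is a direct summand of $\widetilde R_{\mathfrak q}$. This is impossible, because $N_{\mathfrak q}$ is a nonzero torsion module.

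So $R$ is normal, and it is the normalization of $k[\V]^p$.
\end{proof}

\section{Cohomology for the supergroups of classical type}\label{sec:classical}

\subsection{The restricted nullcone of $\gl(m|n)$}

A point of $\V(\gl(m|n))$ is a quadruple of matrices $(u',u'',a,b)$, of sizes $m\times m$, $n\times n$, $m\times n$ and $n\times m$, such that
\begin{equation}\label{eq:GL}
u'a=au'',\qquad bu'=u''b,\qquad u'^p+ab=0,\qquad u''^p+ba=0 .
\end{equation}
Let $N=m+(p-1)n$. Consider the polynomial matrices
\[
M(t)=\begin{pmatrix}t-u'&a\\ b&C(t)\end{pmatrix},
\]
where $u',a,b$ are arbitrary and $C(t)$ is monic of degree $p-1$. The cokernel of $M(t)$ has the basis $e_i$ ($i\le m$), $t^je_{m+i}$ ($i\le n$, $j\le p-2$). The matrices of $t$ in this basis form an affine subspace $\mathcal S\subset\gl_N$. It passes through a nilpotent matrix $X_0$ of type $((p-1)^n,1^m)$, and it is the slice of Mirkovi\'c and Vybornov \cite{MV22}.

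\begin{prop}\label{prop:slice}
The variety $\V(\gl(m|n))$ is isomorphic to $\mathcal S\cap\NN(\gl_N)$. It is normal and Gorenstein.
\end{prop}

\begin{proof}
The trace form pairs $\mathcal S-X_0$ perfectly with the centralizer of $X_0$. So $\mathcal S$ is transversal to the orbit of $X_0$. It is contracted to $X_0$ by a one-parameter group acting through scaling and conjugation. Hence $GL_N\times\mathcal S\to\gl_N$ is smooth. It follows that the scheme $\mathcal S\cap\NN(\gl_N)$ is normal and Gorenstein, as $\NN(\gl_N)$ is.

A point of $\mathcal S$ lies in $\NN(\gl_N)$ if and only if $t^pM(t)^{-1}$ is a polynomial matrix. Expansion at $t=\infty$ shows that this matrix must then have the form
\[
M'(t)=\begin{pmatrix}C'(t)&-a\\-b&t-u''\end{pmatrix},
\]
with $C'$ monic of degree $p-1$. Comparing coefficients, we see that $MM'=t^p$ is equivalent to \eqref{eq:GL} together with
\[
C=\sum_{i=0}^{p-1}u''^{\,i}t^{p-1-i},\qquad C'=\sum_{i=0}^{p-1}u'^{\,i}t^{p-1-i}.
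\]
Since $u''$ is a coefficient of $C$, we obtain a closed embedding of $\V$ into $\mathcal S$ whose image is $\mathcal S\cap\NN(\gl_N)$.
\end{proof}

Lemma~\ref{lem:GLhyp}, Theorem~\ref{thm:main} and Proposition~\ref{prop:slice} together give the following.

\begin{thm}\label{thm:GL}
Let $G=GL(m|n)$, let $p$ be any odd prime, and let $N=m+(p-1)n$. Then
\[
H^*(G_{(1)},k)\cong k[\V(\g)]^{(1)}\cong k[\mathcal S\cap\NN(\gl_N)]^{(1)} .
\]
This ring is a normal Gorenstein domain of dimension $2mn+\dim\NN(\gl_{|m-n|})$. It is generated by the entries of $u',u''$ in degree $2$ and the entries of $a,b$ in degree $p$. Its ideal of relations is the radical of the ideal defined by \eqref{eq:GL}.
\end{thm}

\begin{rem}
For $GL(1|1)$ one obtains the Kleinian singularity $u^p+ab=0$. In general, by \cite{MV22}, the complex form of $\mathcal S\cap\NN(\gl_N)$ is a Nakajima quiver variety of type $A_{p-1}$, with framings $m$ and $n$ at the two ends.
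\end{rem}

\subsection{The orthosymplectic supergroups}

Let $\g=\mathfrak{osp}(m|2n)$ with $m,n\ge1$, and let $p>\max(m,2n)$. We distinguish two cases.
\begin{enumerate}
\item If $m>2n$, put $r=n$, $K=\mathrm{Spin}_m$ and $E=k^m$.
\item If $m$ is even and $m\le2n$, put $r=m/2$, $K=Sp_{2n}$ and $E=k^{2n}$.
\end{enumerate}
Write the natural module as $U\oplus E\oplus U^*$, with $U$ isotropic of dimension $r$. This gives a grading with
\[
L=GL(U)\times K,\qquad\g_1=\Hom(U^*,E),\qquad \g_2=S^2U\ \text{ or }\ \Lambda^2U,
\]
in cases (1) and (2) respectively. The opposite grading is obtained by exchanging $U$ and $U^*$.

\begin{lem}\label{lem:osphyp}
The hypotheses of \S\ref{sec:hyp} hold, with $\fs=\mathfrak{so}_{m-2n}$ in case {\rm(1)} and $\fs=\mathfrak{sp}_{2n-m}$ in case {\rm(2)}.
\end{lem}

\begin{proof}
The scheme $Z$ consists of the maps with isotropic image. Those of rank $i$ form one orbit, of dimension
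\[
i(r-i)+i\dim E-i(i\pm1)/2,
\]
where the sign is $+$ in case (1) and $-$ in case (2). This number is strictly increasing for $i\le r$, and at $i=r$ it equals $\dim\g_1-c$. Along the orbit $O$ of injective maps, the scheme $Z$ is smooth and the orbit map is separable. So $Z$ is an integral complete intersection. For $Y$ we take the space of maximal minors. This proves (A2).

The module $k[\g_1]$ has a good filtration. This follows from the Cauchy filtration, since restriction from $GL(E)$ to $K$ preserves good filtrations when $p$ is odd \cite{Br98}. The module $\Lambda(\g_2^*)$ has a good filtration, being a summand of $\Lambda(U^*\otimes U^*)$. The Koszul resolution now shows that $k[Z]$ has a good filtration, with the same multiplicities as in characteristic zero. By \cite{Ho95}, its highest weights are $(\mu^*,\mu)$, where $\mu$ is a partition with at most $r$ parts. The positive roots of $K$ outside its Levi subgroup of type $GL_r$ are permuted by the symmetric group $S_r$. So the argument of Lemma~\ref{lem:GLhyp} proves (A1).

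Projection to $\operatorname{Lie}K$ identifies $\fl^x$ with the stabilizer of $\operatorname{im}x$. It identifies $\fa$ with the restricted ideal of elements acting as zero on $(\operatorname{im}x)^\perp/\operatorname{im}x$. This ideal has dimension $\dim\g_{-1}-c$, and $\ad x$ is injective on $\g_{-2}$. So the sequence in (A3) is exact. The assertions about $\fs$ are those of \cite{AJ84,FP86}, since $p$ exceeds the Coxeter number. Finally take $\fa'=\fa$. It contains an element which acts as the identity on $U$, and hence invertibly on $\g_2$.
\end{proof}

\begin{thm}\label{thm:osp}
Let $G=OSp(m|2n)$, with $m$ even or $m>2n$, and let $p>\max(m,2n)$. Then $\V(\g)$ is irreducible, and $H^*(G_{(1)},k)\cong k[\widetilde\V(\g)]^{(1)}$.
\end{thm}

\begin{proof}
The Frobenius kernel depends only on $\g$. Apply Lemma~\ref{lem:osphyp} and Theorem~\ref{thm:main}.
\end{proof}

\section{Cohomology for the supergroups of exceptional type}\label{sec:exc}

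\subsection{The grading}

Let $G$ be a simply connected supergroup of exceptional type, as in \cite{CSW}. For $\D$ the parameter $\zeta\in k\setminus\{0,-1\}$ is arbitrary. We have $G_\oo=SL_2\times K$ and $\g_\one=k^2\boxtimes E$, with the following data.
\[
\begin{array}{c|c|c|c|c}
G& p& K&\dim E& S\\ \hline
\D& p\ge3& SL_2\times SL_2&4&\mathbb G_m\\
G(3)& p\ge7& G_2&7&SL_2\\
F(3|1)& p\ge5&\mathrm{Spin}_7&8&SL_3
\end{array}
\]
The superalgebra $\g$ has a nondegenerate invariant form, and its even roots have nonzero length in $k$.

We grade $\g$ by the coroot of the first factor $SL_2$. Then $L=\mathbb G_m\times K$, $\g_{\pm1}\cong E$ and $c=1$. The Weyl group of $SL_2$ exchanges the two gradings. Let $\delta$ and $\varpi$ be the highest weights of $k^2$ and $E$. Let $x$ be a root vector for the isotropic root $\beta=\delta+\varpi$.

Let $P_K\subset K$ be the parabolic subgroup stabilizing the line $kx$, and let $\fn$ be the nilradical of its Lie algebra. In all three cases $\dim\fn=\dim E-2$, and $\langle\varpi,\gamma^\vee\rangle\in\{1,2\}$ for every root $\gamma$ of $\fn$. The group $S$ in the table is the connected stabilizer of $x$ in the Levi subgroup of $P_K$.

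\begin{lem}\label{lem:exchyp}
The hypotheses of \S\ref{sec:hyp} hold.
\end{lem}

\begin{proof}
The map $a\mapsto a^2$ is a nonzero invariant quadratic form on the simple module $E$. So $Z$ is the cone over a smooth quadric. For each root $\gamma$ of $\fn$ we have $[e_{-\gamma},x]\ne0$. Hence $[\fl,x]=T_xZ$, and the quadric is $K/P_K$. This proves (A2), with $O=Z\setminus\{0\}$ and $Y=\g_1^*$.

It also shows that $k[Z]_j=\nabla(-j\delta+j\varpi)$. If two of these weights are linked, then the factor $\mathbb G_m$ forces the values of $j$ to be congruent modulo $p$. So $e$ takes the same value on them, which proves (A1).

Put $h_\beta=[x,e_{-\beta}]\in\fa$. Up to a nonzero scalar, a weight $\mu$ takes the value $(\mu,\beta)$ on $h_\beta$. Thus $\delta(h_\beta)\ne0$, and $h_\beta$ centralizes $\fs$. It follows that
\[
\fl^x=\fs\oplus kh_\beta\oplus\fn .
\]
If $\gamma$ is a root of $\fn$, then
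\[
[x,[e_{-\beta},e_\gamma]]=\gamma(h_\beta)e_\gamma\ne0 .
\]
So $\fa$ contains $kh_\beta\oplus\fn$, which has dimension $\dim E-1$. The kernel of $\ad x$ on $\g_{-1}$ contains the line $[x,\g_{-2}]$. Hence $\fa=kh_\beta\oplus\fn$, and the sequence in (A3) is exact. The assertions about $\fs$ are trivial for $\D$, and follow from \cite{AJ84,FP86} in the other two cases.

The $p$-map is bijective on the Cartan subalgebra. Let $h'$ be the element with $h'^{[p]}=h_\beta$, so that $\mu(h')^p=\mu(h_\beta)$ for every weight $\mu$. Then $h'$ lies in $\fl^x$, centralizes $\fs$, and acts invertibly on $\g_2$. Since $\fn$ is a restricted ideal of $\fl^x$, condition (A4) holds with $\fa'=kh'\oplus\fn$.
\end{proof}

\subsection{The cohomology rings for $\D$, $G(3)$ and $F(3|1)$}

The varieties $\NN(\fs)$ have dimensions $0$, $2$ and $6$. Lemma~\ref{lem:exchyp} and Theorem~\ref{thm:main} therefore give the following.

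\begin{thm}\label{thm:exc}
Let $G$ be of type $\D$ with $p\ge3$, of type $G(3)$ with $p\ge7$, or of type $F(3|1)$ with $p\ge5$. Then $\V(\g)$ is irreducible, of dimension $8$, $16$ or $22$ respectively, and
\[
H^*(G_{(1)},k)\cong k[\widetilde\V(\g)]^{(1)}
\]
as graded $G_\oo$-algebras. In particular the cohomology ring is a normal domain, and $H^i(G_{(1)},k)$ has parity $i$ for every $i$.
\end{thm}

\begin{rem}
Let $L_\oo(\la)$ be the simple $G_\oo$-module of highest weight $\la$. The simple $G$-module $L(p\la)$ is its Frobenius twist. These modules include all those with $d=0$ in the classification of \cite{CSW}, for $p$ as above. By Theorem~\ref{thm:exc}, the Hochschild--Serre spectral sequence for their extensions takes the form
\[
\Ext^i_{G_\oo}\big(L_\oo(\la),\,k[\widetilde\V(\g)]_j\otimes L_\oo(\mu)\big)\ \Longrightarrow\ \Ext^{i+j}_G\big(L(p\la),L(p\mu)\big),
\]
where extensions of both parities are counted. Its initial term involves only the reductive group $G_\oo$.
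\end{rem}

\begin{thebibliography}{BNPP14}

\bibitem[AJ84]{AJ84} H.~H.~Andersen and J.~C.~Jantzen, \emph{Cohomology of induced representations for algebraic groups}, Math. Ann. \textbf{269} (1984), 487--525.

\bibitem[BNPP14]{BNPP14} C.~Bendel, D.~Nakano, B.~Parshall and C.~Pillen, \emph{Cohomology for quantum groups via the geometry of the nullcone}, Mem. Amer. Math. Soc. \textbf{229} (2014), no.~1077.

\bibitem[BIKP21]{BIKP21} D.~Benson, S.~Iyengar, H.~Krause and J.~Pevtsova, \emph{Detecting nilpotence and projectivity over finite unipotent supergroup schemes}, Selecta Math. \textbf{27} (2021); arXiv:1901.08273.

\bibitem[BK79]{BK79} W.~Borho and H.~Kraft, \emph{\"Uber Bahnen und deren Deformationen bei linearen Aktionen reduktiver Gruppen}, Comment. Math. Helv. \textbf{54} (1979), 61--104.

\bibitem[Br98]{Br98} J.~Brundan, \emph{Dense orbits and double cosets}, in: Algebraic groups and their representations, Kluwer, 1998, 259--274.

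\bibitem[CSW]{CSW} S.-J.~Cheng, B.~Shu and W.~Wang, \emph{Modular representations of exceptional supergroups}, arXiv:1801.05077.

\bibitem[CPS93]{CPS93} E.~Cline, B.~Parshall and L.~Scott, \emph{Abstract Kazhdan--Lusztig theories}, T\^ohoku Math. J. \textbf{45} (1993), 511--534.

\bibitem[Do90]{Do90} S.~Donkin, \emph{The normality of closures of conjugacy classes of matrices}, Invent. Math. \textbf{101} (1990), 717--736.

\bibitem[Dr13]{Dr13} C.~Drupieski, \emph{Cohomological finite generation for restricted Lie superalgebras and finite supergroup schemes}, Represent. Theory \textbf{17} (2013), 469--507.

\bibitem[DK19]{DK19} C.~Drupieski and J.~Kujawa, \emph{Graded analogues of one-parameter subgroups and applications to the cohomology of $GL_{m|n(r)}$}, Adv. Math. \textbf{348} (2019); arXiv:1703.10237.

\bibitem[DK21]{DK21} C.~Drupieski and J.~Kujawa, \emph{Support schemes for infinitesimal unipotent supergroups}, Adv. Math. \textbf{384} (2021); arXiv:1811.04840.

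\bibitem[DS05]{DS05} M.~Duflo and V.~Serganova, \emph{On associated variety for Lie superalgebras}, arXiv:math/0509198.

\bibitem[EGA]{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, seconde partie}, Publ. Math. IH\'ES \textbf{24} (1965).

\bibitem[FP86]{FP86} E.~Friedlander and B.~Parshall, \emph{Cohomology of Lie algebras and algebraic groups}, Amer. J. Math. \textbf{108} (1986), 235--253.

\bibitem[GH07]{GH07} I.~Grojnowski and M.~Haiman, \emph{Affine Hecke algebras and positivity of LLT and Macdonald polynomials}, preprint, 2007.

\bibitem[Ho95]{Ho95} R.~Howe, \emph{Perspectives on invariant theory: Schur duality, multiplicity-free actions and beyond}, Israel Math. Conf. Proc. \textbf{8} (1995), 1--182.

\bibitem[Jan03]{Jan03} J.~C.~Jantzen, \emph{Representations of algebraic groups}, second edition, Amer. Math. Soc., 2003.

\bibitem[LT00]{LT00} B.~Leclerc and J.-Y.~Thibon, \emph{Littlewood--Richardson coefficients and Kazhdan--Lusztig polynomials}, Adv. Stud. Pure Math. \textbf{28} (2000), 155--220.

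\bibitem[Mat86]{Mat86} H.~Matsumura, \emph{Commutative ring theory}, Cambridge Univ. Press, 1986.

\bibitem[MvdK92]{MvdK92} V.~Mehta and W.~van der Kallen, \emph{A simultaneous Frobenius splitting for closures of conjugacy classes of nilpotent matrices}, Compositio Math. \textbf{84} (1992), 211--221.

\bibitem[MV22]{MV22} I.~Mirkovi\'c and M.~Vybornov, \emph{Comparison of quiver varieties, loop Grassmannians and nilpotent cones in type $A$}, Adv. Math. \textbf{407} (2022).

\bibitem[SFB97]{SFB97} A.~Suslin, E.~Friedlander and C.~Bendel, \emph{Infinitesimal $1$-parameter subgroups and cohomology}, and \emph{Support varieties for infinitesimal group schemes}, J. Amer. Math. Soc. \textbf{10} (1997), 693--728 and 729--759.

\bibitem[To10]{To10} A.~Touz\'e, \emph{Universal classes for algebraic groups}, Duke Math. J. \textbf{151} (2010), 219--249.

\end{thebibliography}

\end{document}
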